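# Non-uniqueness in continuum percolation on every symmetric space of noncompact type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Poisson–Voronoi percolation has a phase with infinitely many unbounded clusters on every symmetric space of noncompact type, at every intensity. This answers a question of Grebík and Recke, and is new already in $\mathbb H^3$. On the same spaces, every invariant marked random connection model satisfies $\lambda_c<\lambda_u$ unless $\lambda_u=0$. This needs no scaling, integrability, monotonicity or irreducibility assumption. When the degree kernel is bounded, we also obtain the mean-field critical exponents.

## 1. Introduction

Throughout, $X$ is a Riemannian symmetric space of noncompact type, of any dimension and rank. Examples are $\mathbb H^d$, $\mathbb H^2\times\mathbb H^2$ and $SL_n(\mathbb R)/SO(n)$. Let $G$ be the identity component of its isometry group and let $o$ be a base point. "Invariant" means $G$-invariant.

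### 1.1 Results

In **Poisson–Voronoi percolation**, the Voronoi cells of a Poisson process of intensity $\lambda$ on $X$ are coloured black independently with probability $p$. Clusters are the components of the black set. Let $p_c(\lambda)$ be the infimum of those $p$ for which an unbounded cluster exists with positive probability. Define $p_u(\lambda)$ in the same way with "exactly one unbounded cluster".

**Theorem 1.** For every $X$ and every $\lambda>0$,
$$0<p_c(\lambda)<p_u(\lambda).$$
At $p_c(\lambda)$ all clusters are almost surely bounded. For each $p$ in some nonempty interval $(p_c(\lambda),p_1)$ there are almost surely infinitely many unbounded clusters.

For the **marked random connection model**, let $(\mathcal E,\mathcal P)$ be a standard Borel probability space of marks. Give $X\times\mathcal E$ the measure $\nu=dx\otimes\mathcal P$, and write its points as $\mathbf x=(x,a)$. Let $\varphi:(X\times\mathcal E)^2\to[0,1]$ be measurable, symmetric, invariant and not almost everywhere zero. The graph $\xi=\xi_\lambda$ has a Poisson vertex set of intensity $\lambda\nu$, and each pair is joined independently with probability $\varphi(\mathbf x,\mathbf y)$.

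Superscripts denote added vertices, and $\tau_\lambda(\mathbf x,\mathbf y)=\mathbb P(\mathbf x\leftrightarrow\mathbf y\text{ in }\xi^{\mathbf x,\mathbf y})$. Define $\lambda_c$ and $\lambda_u$ as above, using infinite clusters. Let $\lambda_{2\to2}$ be the supremum of those $\lambda$ for which $\tau_\lambda$ is a bounded operator on $L^2(\nu)$.

**Theorem 2.** For every such model $\lambda_c<\infty$. If $\lambda_c>0$, then
$$\lambda_c<\lambda_{2\to2}\le\lambda_u,$$
there is no infinite cluster at $\lambda_c$, and for each $\lambda\in(\lambda_c,\lambda_{2\to2})$ there are almost surely infinitely many. Consequently, either $\lambda_c<\lambda_u$ or $\lambda_c=\lambda_u=0$.

The second alternative does occur, for example for Boolean models whose balls have infinite expected volume [D].

Let $D(a,b)=\int\varphi((o,a),(x,b))\,dx$. Write $\mathbb P^o$ for the law with a vertex added at $o$, carrying an independent mark, and $K_o$ for the cluster of that vertex.

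**Theorem 3.** If $D$ is essentially bounded, then $0<\lambda_c<\infty$ and, as $\varepsilon\downarrow0$ and $n\to\infty$,
$$\mathbb E^o_{\lambda_c-\varepsilon}\#K_o\asymp\varepsilon^{-1},\qquad \mathbb P^o_{\lambda_c+\varepsilon}(\#K_o=\infty)\asymp\varepsilon,\qquad \mathbb P^o_{\lambda_c}(\#K_o\ge n)\asymp n^{-1/2}.$$

In particular, Theorems 2 and 3 apply to the Boolean model of any fixed radius in any $\mathbb H^d$.

### 1.2 Previous results

Benjamini and Schramm [BS96] conjectured that $p_c<p_u$ on nonamenable quasi-transitive graphs. For independent bond percolation, Hutchcroft proved this on hyperbolic and on nonunimodular graphs [H19, H20a], and a recent preprint of OpenAI [O] proves it in general. These theorems do not cover our models, which live on random graphs of unbounded degree. The conjecture is in fact false for unimodular random graphs, even of bounded degree [AH].

For Voronoi percolation, Benjamini and Schramm [BS01] proved Theorem 1 in $\mathbb H^2$ using planar duality. Grebík and Recke [GR, §10] asked whether $p_c(\lambda)<p_u(\lambda)$ for every $X$ and $\lambda$. In $\mathbb H^d$ with $d\ge3$, Irlbeck and Müller [IM] proved $\inf_\lambda p_u(\lambda)>0$. This separates the thresholds whenever $p_c(\lambda)$ is small enough, as is expected at low intensity.

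The gap can be arbitrarily small. In $\mathbb H^d$ both thresholds have the same limit as $\lambda\to\infty$ [BDRS]. In many spaces of higher rank both tend to $0$ as $\lambda\to0$ [GR, DGKRW].

For the Boolean model, Tykesson [T] proved non-uniqueness in $\mathbb H^2$, and in $\mathbb H^d$ for large radius. Dickson [D] proved non-uniqueness and mean-field exponents for classes of marked models in $\mathbb H^d$ after a sufficiently large rescaling. He also treated some models with $\lambda_c=0$. Dickson and Heydenreich [DH] obtained exponents without rescaling in $\mathbb H^2$ and $\mathbb H^3$.

### 1.3 Method and credit

Dickson bounds the spherical transform of the adjacency function. We instead apply the spherical function to whole clusters. A deterministic inequality of Kunze–Stein type (Lemma 4) shows that a *logarithmic* moment of the cluster size controls the $L^2$ norm of the two-point function.

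Such a weak moment bound can be proved directly at criticality. For this we follow Hutchcroft [H20b, H23] in combining an Aizenman–Kesten–Newman estimate [AKN] with a local modification.

Two further steps are needed. For Voronoi percolation, a finite-size criterion that tolerates the dependence (Lemma 7) carries the bound past $p_c$. For connection models, $\lambda_c>0$ by itself forces long edges to have small operator norm (Lemma 11).

The threshold $\lambda_{2\to2}$ and the sprinkling bound (9) follow [H19]. Section 5 adapts arguments from [AN, N, H22, V].

## 2. General tools

We write $|A|$ for volume, $\#S$ for cardinality and $B(x,r)$ for closed balls. Put $B_r=B(o,r)$, $V_r=|B_r|$ and $b_r(x,y)=1_{d(x,y)\le r}$. Constants $c,C>0$ may change from line to line. For $r\ge1$ we have $ce^{cr}\le V_r\le Ce^{Cr}$ and $V_{r+1}\le CV_r$.

Fix a maximal $1$-separated set $N\subset X$. Fix also a Borel partition of $X$ into *tiles* $Q_v\subset B(v,1)$, $v\in N$, with $|Q_v|\ge V_{1/2}$.

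We use the Mecke formula and Harris's inequality [LP] freely. By ergodicity, in both models an infinite cluster exists with probability $0$ or $1$.

### 2.1 The spherical function

Let $\Xi(x,y)$ be Harish-Chandra's spherical function, viewed as an invariant kernel on $X$. Let $G_x$ be the stabiliser of $x$, with its Haar probability measure. We use three classical facts; see [GV, §4.6] and [CHH, Theorem 2].

* **(Ξ1)** $\Xi$ is continuous, symmetric and positive. It equals $1$ on the diagonal, is less than $1$ elsewhere, and satisfies $\Xi(x,y)\le Ce^{-cd(x,y)}$. Moving its arguments by distance at most $1$ changes it by a bounded factor. For some $m\ge1$ and all $r\ge1$, $\int_{B_r}\Xi(o,x)^2dx\le Cr^m$.
* **(Ξ2)** $\int_{G_x}\Xi(gy,z)\,dg=\Xi(x,y)\,\Xi(x,z)$.
* **(Ξ3)** If $f,f'\in L^2(X)$ are invariant under $G_x$ and $G_{x'}$ respectively, then $|\langle f,f'\rangle|\le\Xi(x,x')\|f\|_2\|f'\|_2$.

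Since $G$ is unimodular, every invariant kernel $k\ge0$ satisfies $\int k(o,x)\,dx=\int k(x,o)\,dx$. Put
$$\hat k=\int k(o,x)\,\Xi(o,x)\,dx.$$
By (Ξ2), $\int k(x,y)\Xi(y,z)\,dy=\hat k\,\Xi(x,z)$, and the same holds for the transpose of $k$. This identity and Schur's test give
$$\widehat{k*l}=\hat k\,\hat l,\qquad \|k\|_{2\to2}\le\hat k.\tag{1}$$

**Lemma 4.** Let $H\subset X$ have finite volume, let $S\subset X$ be finite, and let $r\ge1$ and $t_x\ge0$. Put $n_S(x)=\#(S\cap B(x,2))$ and $n(S)=\sum_{x\in S}n_S(x)$. Then, with $C=C(X)$:

* (a) $\iint_{H\times H}\Xi\le C|H|\log^m(2+|H|)$.
* (b) $\sum_{x,y\in S,\ d(x,y)\le r}t_xt_y\,\Xi(x,y)\le Cr^m\sum_{x\in S}t_x^2\,n_S(x)$.
* (c) $\sum_{x,y\in S}\Xi(x,y)\le C\,n(S)\log^m(2+\#S)$.
* (d) $\int\#(S\cap B(z,r))^2\,dz\le Cr^mV_r\,n(S)$.

*Proof.* By (1) and (Ξ1), the pointwise product $\Xi b_r$ has operator norm at most $Cr^m$. Hence the integral in (a) is at most $Cr^m|H|+Ce^{-cr}|H|^2$. Take $r=C\log(2+|H|)$.

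For (b), let $F=\sum_xt_x1_{B(x,1)}$. The left side is at most $C\langle F,(\Xi b_{r+2})F\rangle\le Cr^m\|F\|_2^2$, and $\|F\|_2^2\le V_1\sum_xt_x^2n_S(x)$.

Part (c) follows from (b) by the splitting used for (a). Part (d) follows from (b), because (Ξ3) gives $|B(x,r)\cap B(y,r)|\le V_r\,\Xi(x,y)\,b_{2r}(x,y)$. ∎

### 2.2 Clusters in invariant random graphs

Consider an invariant random graph on a Poisson process $\eta$ of intensity $\lambda$, possibly marked. Open each vertex independently with probability $p\le1$. Under the Palm law $\mathbb P^o$, expressions involving $K_o$ are zero when $o$ is closed.

Unimodularity gives the mass transport principle $\mathbb E^o\sum_xF(o,x)=\mathbb E^o\sum_xF(x,o)$ for equivariant $F\ge0$. If all clusters are finite, it also gives
$$\mathbb E\sum_Kf_K(o)=\lambda\,\mathbb E^o\Big[\frac1{\#K_o}\int_X f_{K_o}\Big],\qquad \mathbb E^o\Big[\frac1{\#K_o}\sum_{x\in K_o}g(x)\Big]=\mathbb E^o[g(o);\,o\text{ open}].\tag{2}$$
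Here the functions $f_K\ge0$ on $X$ and the weights $g(x)\ge0$ are assigned equivariantly to clusters and vertices.

**Lemma 5.** Suppose each cluster $K$ carries, equivariantly, a nonzero measure $\mu_K$ on $X$, and that $\mathbb E\sup_K\mu_K(B_r)^2\le CV_r$ for all $r\ge1$. Then the number of infinite clusters is almost surely $0$ or $\infty$.

*Proof.* Suppose the event $\mathcal N$ that there are exactly $j$ of them has positive probability, where $1\le j<\infty$. Then $\mathbb E[\sum_{K\text{ infinite}}\mu_K(\cdot);\mathcal N]$ is a nonzero, locally finite, invariant measure. It therefore equals $a\,dx$ with $a>0$. By Jensen's inequality $(aV_r/j)^2\le CV_r$, which is false for large $r$. ∎

Call a vertex an *$n$-junction* if, once it is closed, it is adjacent to two distinct open clusters with at least $n$ vertices each. The next lemma is a site version of the two-ghost inequality of [H20b]. It needs no degree bound.

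**Lemma 6.** Suppose the graph is locally finite, $0<p<1$, and all clusters are finite. Then
$$\mathbb P^o(o\text{ is an $n$-junction})\le Cn^{-1/2},$$
where $C$ depends only on $p$ and is bounded on compact subsets of $(0,1)$.

*Proof.* Let $f(s)=\min(s/n,1)$. Let $s_1,s_2,\dots$ be the sizes of the clusters adjacent to $o$ once $o$ is closed. They are independent of the state of $o$. Since $f$ is subadditive and at most $1$,
$$\sum_if(s_i)-f\Big(1+\sum_is_i\Big)\ge 1_{\{o\text{ is an $n$-junction}\}}-\frac1n .$$
Let $s=\#K_o$ and let $b$ be the number of closed vertices adjacent to $K_o$. Mass transport gives $(1-p)\,\mathbb E^o\sum_if(s_i)=\mathbb E^o[bf(s)/s]$. Also $p\,\mathbb E^of(1+\sum_is_i)=\mathbb E^of(s)$. With $Z=b/(1-p)-s/p$, the junction probability is therefore at most
$$\frac1n+\mathbb E^o\frac{Z^+}{\max(s,n)}.$$

Given the graph, the probabilities of the possible finite clusters of $o$ at parameter $p-t$ sum to at most one. Thus
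$$\mathbb E^o\big[(1-t/p)^s(1+t/(1-p))^b;\ s\ge1\big]\le1.$$
For $0<t\le c$ and $Z\ge0$, the logarithm of the integrand is at least $tZ-Ct^2(s+b)\ge tZ/2-Ct^2s$, because $b\le Z+s/p$. Taking $t=c\ell^{-1/2}$ gives $\mathbb E^o[Z^+;s\le\ell]\le C\sqrt\ell$. Apply this with $\ell=2^jn$ and sum over the dyadic ranges of $s$. ∎

## 3. Voronoi percolation

Fix $\lambda>0$ and put $\varrho(z)=d(z,\eta)$. We identify a cluster with its set of nuclei. Clusters are then those of site percolation on the Delaunay graph, in which two nuclei are adjacent when their closed cells meet.

### 3.1 Local geometry

Let $\Lambda(u)=\sup\{\varrho(z):d(z,u)\le\varrho(z)+3\}$. Suppose $\Lambda(u)>t\ge2$. Moving a suitable $z$ towards $u$ gives a point $z'\in B(u,t+3)$ with $\varrho(z')\ge t$. Hence some $v\in N\cap B(u,t+4)$ has $\varrho(v)\ge t-1$, and
$$\mathbb P(\Lambda(u)>t)\le CV_{t+5}\,e^{-\lambda V_{t-1}}\le C\exp(-ce^{ct}).\tag{3}$$
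The cell of a nucleus added at $o$ lies in $B(o,\Lambda(o))$, where $\Lambda$ is computed before the addition. So its radius obeys the same bound. In particular, cells are compact, the Delaunay graph is connected and locally finite, and a cluster is unbounded exactly when it is infinite.

A cell meeting $B(z,1)$ has its nucleus in $B(z,\varrho(z)+2)$. For large $s$, choose $t$ with $\lambda V_{t+2}=s/2$. Then
$$\mathbb P(\text{more than $s$ cells meet }B(z,1))\le e^{-\lambda V_t}+\mathbb P(\eta(B_{t+2})>s)\le Ce^{-cs}.\tag{4}$$

### 3.2 A finite-size criterion

For compact $\gamma\subset X$ define its *halos* by $H_t(\gamma)=\bigcup_{z\in\gamma}B(z,\varrho(z)+t)$. For $R\ge1$ consider the invariant kernels
$$\begin{aligned}
\tau_p(u,u')&=\mathbb P_p(\text{some cluster has nuclei in both }B(u,1)\text{ and }B(u',1)),\\
f_{p,R}(u,u')&=\mathbb P_p(u,u'\in H_3(\gamma)\text{ for some black curve $\gamma$ of diameter }R),\\
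g_R(u,u')&=\mathbb P(u,u'\in H_3(\gamma)\text{ for some curve $\gamma$ of diameter at most }R).
\end{aligned}$$
The last event forces $d(u,u')\le2\Lambda(u)+2R+6$, so $\int g_R(o,u)\,du<\infty$ by (3). Clearly $f_{p,R}\le g_R$.

Given $\eta$, the event defining $f_{p,R}(u,u')$ depends only on the finitely many cells meeting $B(u,\Lambda(u)+R+3)$. By dominated convergence, both $\hat f_{p,R}$ and $\int f_{p,R}(o,u)\,du$ are continuous in $p\in[0,1]$.

**Lemma 7.** Let $A=1/V_{1/2}$. For all $p$ and $R$,
$$\tau_p\le\sum_{k\ge0}A^{k+2}\;b_4*f_{p,R}^{*k}*g_R*b_4 .$$
In particular, $\hat\tau_p<\infty$ if $A\hat f_{p,R}<1$ for some $R$.

It is essential that $A$ does not depend on $R$.

*Proof.* Let $\gamma:[0,1]\to X$ be a black curve from a nucleus $x\in B(u,1)$ to a nucleus $y\in B(u',1)$. Put $s_1=0$ and choose $v_0\in N\cap B(x,1)$. Given $s_i$, proceed as follows.

* If $\gamma[s_i,1]$ has diameter at most $R$, put $t_i=1$. Otherwise choose $t_i$ so that $\gamma[s_i,t_i]$ has diameter $R$. Put $\gamma_i=\gamma[s_i,t_i]$.
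* Let $s_{i+1}$ be the largest $s$ for which $H_2(\{\gamma(s)\})$ meets the finite set $N\cap H_2(\gamma_i)$. Let $v_i$ be a point of this intersection.

We have $s_{i+1}\ge t_i$. We stop when $s_{i+1}=1$. By uniform continuity this happens at some finite step $i=k+1$.

The pieces $\gamma_1,\dots,\gamma_k$ have diameter $R$, and $\gamma_{k+1}$ has diameter at most $R$. We have $v_{i-1},v_i\in H_2(\gamma_i)$ for each $i$. Also $d(v_{k+1},y)\le2$, because $\varrho(y)=0$.

Let $i\le k$, so that $s_{i+1}<1$. By maximality and continuity,
$$d(w,\gamma(s))\ge\varrho(\gamma(s))+2\qquad\text{for all }w\in N\cap H_2(\gamma_i)\text{ and }s\ge s_{i+1}.$$
Hence the sets $W_i=N\cap H_1(\gamma_i)$, $1\le i\le k+1$, are pairwise disjoint.

The tiles indexed by $W_i$ cover $H_0(\gamma_i)$. In any coloured configuration that agrees with ours on those tiles, each point of $\gamma_i$ has the same nearest nuclei. So $\gamma_i$ is still black and has the same halos.

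Let $F_i$ be the event that $v_{i-1},v_i\in H_2(\gamma')$ for some black curve $\gamma'$ of diameter $R$, or of diameter at most $R$ when $i=k+1$. We have shown that $F_1,\dots,F_{k+1}$ are forced by the contents of pairwise disjoint finite sets of tiles.

The contents of different tiles are independent. For fixed $v_0,\dots,v_{k+1}$, the van den Berg–Kesten–Reimer inequality bounds the probability of this disjoint occurrence by $\prod_i\mathbb P_p(F_i)$. That inequality holds for arbitrary events in finite products of standard Borel probability spaces [R, AGH]. To apply it, first allow only curves with $N\cap H_1(\gamma')$ inside a fixed finite set, and then let that set increase to $N$. The events are analytic, so they lie in Borel sets of the same probability.

For any $u_i\in Q_{v_i}$, the product is at most
$$b_4(u,u_0)\prod_{i=1}^kf_{p,R}(u_{i-1},u_i)\;g_R(u_k,u_{k+1})\;b_4(u_{k+1},u').$$
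Average over $u_i\in Q_{v_i}$, and sum over the $v_i$ and over $k$. The last assertion of the lemma follows from (1). ∎

As $p\downarrow0$ we have $\int f_{p,1}(o,u)\,du\to0$. For small $p$, Lemma 7 therefore gives $\int\tau_p(o,u)\,du<\infty$. Hence $p_c>0$.

### 3.3 Critical clusters

**Lemma 8.** We have $p_c<1$ and $\mathbb P^o_{p_c}(\#K_o\ge n)\le Ce^{-c\sqrt{\log n}}$.

*Proof.* Let $p<p_c$ and $r\ge1$. By (2) and Lemma 4(d),
$$\mathbb E_p\sum_K\#(K\cap B_r)^2\le Cr^mV_r\,\mathbb E^o\eta(B_2)\le Cr^mV_r,\tag{5}$$
with $C$ independent of $p$. If $p_c=1$, letting $p\uparrow1$ would give $\lambda^2V_r^2\le Cr^mV_r$ for all $r$, which is false. So $p_c<1$.

Now let $p\in[p_c/2,p_c)$ and $\delta_n=\mathbb P_p^o(\#K_o\ge n)$. Let $\mathcal T$ be the event that two distinct clusters of size at least $n$ have nuclei in $B_r$.

The number of nuclei in $B_r$ that lie in clusters of size at least $n$ has mean $\lambda V_r\delta_n$. Its square is at most $\sum_K\#(K\cap B_r)^2+\eta(B_r)^21_{\mathcal T}$. By (5) and Cauchy–Schwarz,
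$$\delta_n^2\le Ce^{-cr}+C\,\mathbb P_p(\mathcal T)^{1/2}.\tag{6}$$

Let $\mathcal G$ be the event that each ball $B(v,1)$ with $v\in N\cap B_{r+1}$ meets at most $C_1r$ cells. By (4), $\mathbb P(\mathcal G^c)\le Ce^{-r}$ if $C_1$ is large. Condition on $\eta\in\mathcal G$, so that $\eta(B_r)\le e^{Cr}$.

For nuclei $x,y\in B_r$, the broken geodesic from $x$ through $o$ to $y$ meets at most $Cr$ tiles. It therefore meets at most $Cr^2$ cells, and their nuclei lie in $B_{3r}$. Among these nuclei, fix a Delaunay path from $x$ to $y$.

Suppose $x$ and $y$ lie in distinct clusters of size at least $n$. Recolour the vertices of the path black, one at a time. The vertex that first joins the two clusters is an $n$-junction at that moment. Forcing $j$ specified vertices to be black increases the probability of any event by a factor of at most $p^{-j}$. Summing over $x$, $y$ and the position on the path gives, on $\mathcal G$,
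$$\mathbb P_p(\mathcal T\mid\eta)\le e^{Cr^2}\sum_{z\in\eta\cap B_{3r}}\mathbb P_p(z\text{ is an $n$-junction}\mid\eta).$$
By Lemma 6, $\mathbb P_p(\mathcal T)\le Ce^{-r}+e^{Cr^2}n^{-1/2}$. Inserting this in (6),
$$\delta_n^2\le Ce^{-cr}+e^{Cr^2}n^{-1/4}.$$
Take $r$ to be a small multiple of $\sqrt{\log n}$. This proves the bound uniformly for $p\in[p_c/2,p_c)$. Finally let $p\uparrow p_c$ in the monotone coupling. ∎

### 3.4 Proof of Theorem 1

By Lemma 8, all critical clusters are finite. For such a cluster $K$, let $Z_K$ be the union of its cells and let $H_K=H_3(Z_K)$. Every black curve lies in some $Z_K$. By (2) and Lemma 4(a),
$$\begin{aligned}\hat f_{p_c,R}&\le\mathbb E\sum_{K:\ \operatorname{diam}Z_K\ge R}1_{H_K}(o)\int_{H_K}\Xi(o,u)\,du\\&\le C\,\mathbb E^o\Big[\frac{|H_{K_o}|\log^m(2+|H_{K_o}|)}{\#K_o};\ \operatorname{diam}Z_{K_o}\ge R\Big].\end{aligned}\tag{7}$$

Let $\rho_x$ be the radius of the cell of $x$ about its nucleus, and put $w(x)=1+V_{2\rho_x+3}$. Let $\bar w$ be the average of $w$ over $K_o$. Then $|H_{K_o}|\le\bar w\,\#K_o$, so the fraction in (7) is at most
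$$C\big(\bar w^2+\log^{2m}(2+\#K_o)\big).$$
By Jensen's inequality, (2) and (3), $\mathbb E^o\bar w^2\le\mathbb E^ow(o)^2<\infty$. The logarithmic term is integrable by Lemma 8. Dominated convergence now gives $\hat f_{p_c,R}\to0$ as $R\to\infty$.

Fix $R$ with $A\hat f_{p_c,R}<1$. By continuity in $p$, there is $p_1\in(p_c,1)$ with $A\hat f_{p_1,R}<1$. By Lemma 7 and monotonicity, $\hat\tau_p<\infty$ for all $p\le p_1$.

For such $p$, let $\mu_K$ be volume restricted to the $1$-neighbourhood of the nuclei of $K$. By (1),
$$\mathbb E_p\sup_K\mu_K(B_r)^2\le\iint_{B_r\times B_r}\tau_p\le\hat\tau_pV_r.$$
By Lemma 5 there are $0$ or $\infty$ infinite clusters. When $p>p_c$ there is at least one. Hence $p_u\ge p_1>p_c$. ∎

## 4. Random connection models

### 4.1 Preliminaries

For an invariant kernel $k\ge0$ on $X\times\mathcal E$, put $\hat k(a,b)=\int k((o,a),(x,b))\,\Xi(o,x)\,dx$, and regard $\hat k$ as an operator on $L^2(\mathcal P)$. Applying (1) to each pair of marks gives
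$$\widehat{k*l}=\hat k\,\hat l,\qquad \langle f,kg\rangle\le\iint\hat k(a,b)\,\|f(\cdot,a)\|_2\,\|g(\cdot,b)\|_2\,\mathcal P(da)\mathcal P(db).\tag{8}$$
In particular $\|k\|\le\|\hat k\|$, both norms being $L^2$ operator norms.

For a finite set $S$ of marked points, let $c_S(\mathbf y)=1-\prod_{\mathbf x\in S}(1-\varphi(\mathbf x,\mathbf y))$. This is the probability that $\mathbf y$ is adjacent to $S$. We need the following form of the BK inequality (compare [HHLM]).

**Lemma 9.** Add finitely many vertices to $\xi$, and let $\{\mathbf x_i,\mathbf y_i\}$ be distinct pairs of them. The probability that these pairs are joined by paths whose interiors are disjoint and consist of Poisson points is at most $\prod_i\tau_\lambda(\mathbf x_i,\mathbf y_i)$.

*Proof.* It suffices to work in a window of finite measure $v$. Sample $M$ independent points in the window, together with all edges, and retain each point with probability $\lambda v/M$. As $M\to\infty$ this converges in total variation to the model in the window.

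Given the sampled graph, apply the usual BK inequality. It bounds our probability by the probability that, for each $i$, the $i$-th connection occurs in the $i$-th of several independently retained sets. These sets are disjoint with probability tending to one. When they are disjoint, the connections use independent points and edges. ∎

Cut a self-avoiding path in $\xi_{\lambda+\varepsilon}$ at its vertices outside $\xi_\lambda$. The Mecke formula and Lemma 9 give
$$\tau_{\lambda+\varepsilon}\le\sum_{j\ge0}\varepsilon^j\,\tau_\lambda^{*(j+1)}.\tag{9}$$

The next lemma lets us discard poorly connected marks.

**Lemma 10.** Let $J\ge0$ be bounded and symmetric on $\mathcal E^2$, and let $g\ge0$ be integrable. There is a measurable $E\subset\mathcal E$ with
$$\int_EJ(a,b)\,\mathcal P(db)\ge g(a)\quad(a\in E),\qquad \iint_{(E\times E)^c}J\le2\int g .$$

*Proof.* Let $E_0=\mathcal E$, $E_{i+1}=\{a\in E_i:\int_{E_i}J(a,b)\mathcal P(db)\ge g(a)\}$, and $E=\bigcap_iE_i$. The first property follows by dominated convergence. For the second, every pair outside $E\times E$ has, for some $i$, one coordinate in $E_i\setminus E_{i+1}$ and the other in $E_i$. ∎

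### 4.2 Long edges are negligible

Let $D_R(a,b)=\int_{B_R}\varphi((o,a),(x,b))\,dx$. This kernel is symmetric and bounded by $V_R$.

**Lemma 11.** If $\lambda_c>0$, then $\|D_R\|\le CR^m$ for all $R\ge1$. Consequently $\|\widehat{\varphi1_{d>R}}\|\to0$ as $R\to\infty$.

*Proof.* The second claim follows from the first, since $\widehat{\varphi1_{d>R}}\le C\sum_{j\ge\lfloor R\rfloor}e^{-cj}D_{j+1}$.

Fix $0<\lambda<\lambda_c$ and suppose $\|D_R\|>8L$. We show that $L\le CR^m$.

*Weights.* Choose a bounded $u\ge0$ with $\|u\|_2\le1$ and $\langle u,D_Ru\rangle>8L$. Put $w=u+1$, so that $\|w\|_2\le2$. Apply Lemma 10 with $J(a,b)=w(a)D_R(a,b)w(b)$ and $g=Lw^2$. Since $2\int g\le8L<\iint J$, the resulting set $E$ has positive measure. With $\kappa_0=1/(2\sup w)$ and $\kappa=\kappa_0w$, we have
$$\kappa_0\le\kappa\le\tfrac12,\qquad\int\kappa\,d\mathcal P\le2\kappa_0,\qquad\int_ED_R(a,b)\kappa(b)\,\mathcal P(db)\ge L\kappa(a)\quad(a\in E).$$

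*Expansion.* Let $S\subset X\times E$ be finite, with at most one point per tile. Write $\kappa(S)$ for the sum of $\kappa$ over its marks. Fix a mark $b$. Put $f_{\mathbf x}(y)=\varphi(\mathbf x,(y,b))\,b_R(x,y)$ and $F=\sum_{\mathbf x\in S}f_{\mathbf x}$.

Each $f_{\mathbf x}$ is $G_x$-invariant, is at most $1$, and is supported in $B(x,R)$. By (Ξ3) and Lemma 4(b),
$$\int F^2\le CR^m\sum_{\mathbf x\in S}\|f_{\mathbf x}\|_2^2\le CR^m\int F .$$
Since $c_S(y,b)\ge1-e^{-F(y)}\ge F(y)/(1+F(y))$, Cauchy–Schwarz gives
$$\int c_S(y,b)\,dy\ge cR^{-m}\int F=cR^{-m}\sum_{(x,a)\in S}D_R(a,b).$$
Integrating against $\kappa(b)$,
$$\int_{X\times E}\kappa\,c_S\,d\nu\ge cR^{-m}L\,\kappa(S).\tag{10}$$

*Change of measure.* Keep a Poisson point only if it is alone in its tile and has its mark in $E$. Independently for each $v$, the tile $Q_v$ then contains a kept point with $\nu$-density $\alpha_v=\lambda e^{-\lambda|Q_v|}$. Note that $c\le\alpha_v\le1/|Q_v|$.

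Condition one tile to contain a kept point $\mathbf x_0$, and let $K$ be its cluster among the kept points. For almost every $\mathbf x_0$ this cluster is almost surely finite, because $\lambda<\lambda_c$. Its law has density
$$\mathbb P(S\text{ spans a connected graph})\prod_{\mathbf y\in S\setminus\{\mathbf x_0\}}\alpha_{v(\mathbf y)}\ \prod_{v\notin v(S)}(1-q_v),\qquad q_v=\alpha_v\int_{Q_v\times E}c_S\,d\nu,$$
where $v(\mathbf y)$ indexes the tile of $\mathbf y$.

Now delete each point other than $\mathbf x_0$ independently with probability $\kappa$. In the density, each $\alpha_{v(\mathbf y)}$ gains a factor $1-\kappa\ge e^{-2\kappa}$. Each $1-q_v$ becomes
$$1-q_v+t_v\ge(1-q_v)e^{t_v/2},\qquad t_v=\alpha_v\int_{Q_v\times E}\kappa\,c_S\,d\nu\le2\kappa_0\le1.$$
The tiles occupied by $S$ contribute at most $2\kappa(S)$ to $\sum_vt_v$. By (10), the new density is therefore at least the old one times
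$$\exp\big((cR^{-m}L-3)\,\kappa(S)\big).$$
The old density has total mass one, and the new one has total mass at most one. Hence $cR^{-m}L\le3$. ∎

### 4.3 An auxiliary random walk

Fix $R\ge1$ and $\epsilon>0$ with $2\epsilon<\iint D_R$. From now on constants may depend on both. Let $E$ be the set given by Lemma 10 for $J=D_R$ and $g=\epsilon$. It has positive measure.

Let $\psi$ be the restriction of $\varphi$ to pairs at distance at most $R$ with both marks in $E$. For $a\in E$ put $\deg(a)=\int_ED_R(a,b)\mathcal P(db)\in[\epsilon,V_R]$. Consider the Markov kernel on $X\times E$ given by
$$P(\mathbf x,d\mathbf y)=\psi(\mathbf x,\mathbf y)\,\nu(d\mathbf y)/\deg(\mathbf x),$$
and let $p_k$ be its $k$-step density. It is reversible for $\deg\cdot\nu$. Its marks have the stationary law $\pi$ proportional to $\deg\cdot\mathcal P$ on $E$.

Choose $r_0$ with $V_{r_0}=\epsilon/2$. A step has length at least $r_0$ with probability at least $1/2$. By (Ξ1), there is $\sigma<1$ with $\int\hat\psi(a,b)\mathcal P(db)\le\sigma\deg(a)$ for all $a\in E$. Since $\hat\psi$ is symmetric, (8) and Cauchy–Schwarz give
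$$\|P\|_{L^2(\deg\cdot\nu)}\le\sigma.$$

Let $Y_0$ have uniform position in $B_1$ and a mark of law $\pi$. Let $(Y_i)_{i\ge0}$ and $(Y_{-i})_{i\ge0}$ be conditionally independent walks from $Y_0$, independent of $\xi$. For $k\ge1$ put $\mathbb B=B_{kR+1}\times\mathcal E$. The vector $(Y_{-k},\dots,Y_k)$ lies in $\mathbb B^{2k+1}$ and has density at most
$$C^k\prod_{i=-k}^{k-1}\varphi(\mathbf y_i,\mathbf y_{i+1}).\tag{11}$$

The following is an analogue of a lemma of Schramm for percolation on graphs.

**Lemma 12.** If $0<\lambda<\lambda_c$, then $\mathbb E\,\tau_\lambda(Y_{-k},Y_k)\le C(1+\lambda^{-1})\sigma^{2k}$, with $C$ independent of $\lambda$ and $k$. Moreover $\lambda_c<\infty$.

*Proof.* By invariance and the Mecke formula, $\lambda^2\,\mathbb E\,\tau_\lambda(Y_{-k},Y_k)\le\mathbb E\sum_Kf_K(o)$, where
$$f_K(z)=\int\Big(\sum_{\mathbf x\in K}p_k((z,a),\mathbf x)\Big)^2\pi(da).$$
The inner sum is $P^{k-1}$ applied to a function bounded by $\epsilon^{-1}\#(K\cap B(\cdot,R))$. By Lemma 4(d), $\int f_K\le C\sigma^{2k}n(K)$. By (2), $\mathbb E\sum_Kf_K(o)\le C\sigma^{2k}\lambda(1+\lambda V_2)$. This proves the bound.

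By (11), $\varphi^{*2k}(Y_{-k},Y_k)>0$ almost surely. So at intensity $1$ the two points are joined by a path of $2k$ edges with positive probability. Superposing independent Poisson processes shows that $\tau_\lambda(Y_{-k},Y_k)\to1$ as $\lambda\to\infty$. If $\lambda_c=\infty$, this contradicts the bound for large $k$. ∎

Let $g:\mathbb N\to[0,\infty)$ be nondecreasing. Let $K_\pm$ be the clusters of $Y_{\pm k}$ in $\xi^{Y_{-k},Y_k}$, and put
$$U=g(\#K_-)\,g(\#K_+)\,1_{K_-\ne K_+}.$$
Let $\Sigma(\mathbf y)$ be the maximum of $g(\#K)g(\#K')$ over distinct clusters $K,K'$ of $\xi$ that are adjacent to $\mathbf y$ in $\xi^{\mathbf y}$. It is zero if there is no such pair.

**Lemma 13.** For $\lambda<\lambda_c$ bounded away from $0$, and any $\ell\le\infty$,
$$\mathbb E[U;\eta(\mathbb B)\le\ell]\le e^{Ck^2}\int_{\mathbb B}\mathbb E\big[\Sigma(\mathbf y)\,\eta(\mathbb B)^{2k};\ \eta(\mathbb B)\le\ell+2k\big]\,\nu(d\mathbf y).$$

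*Proof.* The product in (11) is the probability that all the edges $\mathbf y_i\mathbf y_{i+1}$ are present when all the $\mathbf y_i$ are added. These edges are independent of $\xi^{\mathbf y_{-k},\mathbf y_k}$.

Suppose they are present and $U>0$. Add $\mathbf y_{-k+1},\dots,\mathbf y_{k-1}$ in order, and let $\mathbf y_j$ be the first point that joins the two clusters. Then $U\le\Sigma(\mathbf y_j)$, where $\Sigma$ is computed in the graph that contains the $l\le2k$ previously added points.

Sum over $j$. The Mecke formula absorbs those $l$ points into the Poisson process, at the cost of a factor $\lambda^{-l}\eta(\mathbb B)^l$. Integrating over the points not yet added costs at most $(1+\nu(\mathbb B))^{2k}\le e^{Ck^2}$. ∎

### 4.4 Proof of Theorem 2

Assume $\lambda_c>0$. The estimates below are uniform in $\lambda\in[\lambda_c/2,\lambda_c)$.

*Step 1: the cluster tail.* Let $\delta_n$ be the probability that the cluster of $Y_0$ in $\xi^{Y_0}$ has at least $n$ vertices. Consider the corresponding events for $Y_k$ in $\xi^{Y_k}$ and for $Y_{-k}$ in $\xi^{Y_{-k}}$. Each has probability $\delta_n$, and they are conditionally independent and equally likely given $(\xi,Y_0)$. By Jensen's inequality both occur with probability at least $\delta_n^2$. Taking $g=1_{[n,\infty)}$, Lemma 12 gives
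$$\delta_n^2\le C\sigma^{2k}+\mathbb EU.$$

The graph $\xi_\lambda$ is site percolation with $p=1/2$ on $\xi_{2\lambda}$, which is locally finite because $\xi_\lambda$ is. Lemma 6 therefore gives $\int\mathbb E\,\Sigma((o,a))\,\mathcal P(da)\le Cn^{-1/2}$. Also $\mathbb E\,\eta(\mathbb B)^{4k}\le(\lambda\nu(\mathbb B)+4k)^{4k}\le e^{Ck^2}$. By Lemma 13 with $\ell=\infty$ and Cauchy–Schwarz, $\mathbb EU\le e^{Ck^2}n^{-1/4}$.

Take $k$ to be about a small multiple of $\sqrt{\log n}$. Writing $a_o$ for the mark of the root, we obtain
$$\mathbb P^o_\lambda(a_o\in E,\ \#K_o\ge n)\le Ce^{-c\sqrt{\log n}}.\tag{12}$$

This bound passes to $\lambda_c$ by monotone convergence. Let $A$ be the set of marks that percolate with positive probability at $\lambda_c$. Up to a null set, $A$ is disjoint from $E$, so $\iint_{A\times\mathcal E}D_R\le2\epsilon$. Let $\epsilon\downarrow0$ and then $R\to\infty$. We find that vertices with marks in $A$ are almost surely isolated, so $\mathcal P(A)=0$. Thus there is no infinite cluster at $\lambda_c$.

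*Step 2: averaging over marks.* Apply Lemma 4(c) to the points of $K_o$ with marks in $E$. Using the Mecke formula, and (2) twice,
$$\lambda\iint_{E\times E}\hat\tau_\lambda\le C\,\mathbb E^o\big[1_{a_o\in E}\,\eta(B_2)\log^m(2+\#K_o)\big]\le C.$$
The last inequality uses Cauchy–Schwarz and (12). Since $\hat\psi\le V_R1_{E\times E}$, the kernel $\hat\psi\hat\tau_\lambda\hat\psi$ is bounded pointwise by a constant. Hence $\|\hat\psi\hat\tau_\lambda\hat\psi\|\le C$.

*Step 3: the operator norm.* Let $\varphi'=\varphi-\psi$. Bounding the second term below by its Hilbert–Schmidt norm,
$$\|\hat\varphi'\|\le\|\widehat{\varphi1_{d>R}}\|+\|D_R1_{(E\times E)^c}\|\le\|\widehat{\varphi1_{d>R}}\|+\sqrt{2\epsilon V_R}.$$
By Lemma 11 we may choose $R$ and then $\epsilon$ so that $\lambda_c\|\hat\varphi'\|\le1/2$. The operator $\Gamma=\sum_{j\ge0}(\lambda\varphi')^{*j}$ then has norm at most $2$.

Every edge is either a $\psi$-edge or a $\varphi'$-edge. Decompose a self-avoiding path at its first and last $\psi$-edges, if it has any. The Mecke formula gives
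$$\tau_\lambda\le\Gamma*\varphi'+\Gamma*\big(\psi+\lambda\,\psi*\psi+\lambda^2\,\psi*\tau_\lambda*\psi\big)*\Gamma .$$
By (8) and Step 2, $\sup_{\lambda<\lambda_c}\|\tau_\lambda\|<\infty$. Applying (9) with $\lambda$ close to $\lambda_c$ shows that $\lambda_{2\to2}>\lambda_c$.

Finally, for $\lambda<\lambda_{2\to2}$,
$$\mathbb E\sum_K\#(K\cap B_r)^2\le(\lambda+\lambda^2\|\tau_\lambda\|)\,V_r .$$
Lemma 5, with counting measures, shows that there are $0$ or $\infty$ infinite clusters. The remaining assertions follow. ∎

## 5. Proof of Theorem 3

Assume $D\le\Delta$ almost everywhere. Let $\chi_a$ be the expected cluster size of a root with mark $a$. Put $\chi=\int\chi_a\,\mathcal P(da)$ and $\chi^*=\operatorname{ess\,sup}\chi_a$. Summing over the neighbours of the root gives
$$\chi_a\le1+\lambda\int D(a,b)\chi_b\,\mathcal P(db)\le1+\lambda\Delta\chi.\tag{13}$$
Let $\lambda_T=\sup\{\lambda:\chi<\infty\}$. Path counting gives $1/\Delta\le\lambda_T\le\lambda_c$. We prove the estimates with $\lambda_T$ in place of $\lambda_c$, and show in Step 4 that the two coincide.

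We use two standard consequences of the Mecke formula. On finite sets, the cluster of an added point has density
$$\lambda^{\#S-1}\,\mathbb P(S\text{ spans a connected graph})\,e^{-\lambda\int c_S\,d\nu}.\tag{14}$$
Given that this cluster equals $S$, the rest of the graph is a connection model with intensity $\lambda(1-c_S)\nu$.

**Step 1: the lower bound on $\chi$.** The row integrals of $\tau_\lambda$ are at most $\chi^*/\lambda$. By (9), $\chi(\lambda+\varepsilon)<\infty$ whenever $\varepsilon\chi^*(\lambda)<\lambda$. With (13), this gives $\chi(\lambda)\ge c/(\lambda_T-\lambda)$ for $\lambda$ near $\lambda_T$.

**Step 2: the upper bound on $\chi$.** We have $\iint_{E^c\times\mathcal E}D\le2\epsilon+\iint(D-D_R)$. This is as small as we like for suitable $R$ and $\epsilon$. By (13) and Step 1, we can then arrange that $\int_{E^c}\chi_a\,\mathcal P(da)\le\chi/2$ for $\lambda$ near $\lambda_T$. Hence $\int\chi_a\,\pi(da)\ge c\chi$.

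Take $g(s)=s$ in the definition of $U$. Condition on $Y_{-k}=\mathbf x$ and $Y_k=\mathbf y$, with marks $a$ and $b$, and let $S$ be the cluster of $\mathbf x$ in $\xi^{\mathbf x}$. Given $S$, the variable $\#K_+1_{K_+\ne K_-}$ is distributed as the cluster size of $\mathbf y$ in an independent copy of $\xi^{\mathbf y}$ from which each vertex $\mathbf u$, including $\mathbf y$, is deleted with probability $c_S(\mathbf u)$.

A vertex is lost from this cluster only if a deleted vertex lies on a self-avoiding path to it from $\mathbf y$. By Lemma 9, the expected loss is at most
$$\chi^*\Big(c_S(\mathbf y)+\lambda\int\tau_\lambda(\mathbf y,\mathbf u)\,c_S(\mathbf u)\,\nu(d\mathbf u)\Big).$$
If $\mathbf u$ is adjacent to $S$, then each vertex of $S$ is joined within $S$ to a path from $\mathbf x$ to $\mathbf u$. Applying Lemma 9 at the branch point gives
$$\mathbb E[\#S\;c_S(\mathbf u)]\le\chi^*\,(\tau_\lambda+\lambda\tau_\lambda^{*2})(\mathbf x,\mathbf u).$$
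Therefore
$$\mathbb E[U\mid\mathbf x,\mathbf y]\ge\chi_a\chi_b-(\chi^*)^2\,\Theta(\mathbf x,\mathbf y),\qquad\Theta=\tau_\lambda+2\lambda\tau_\lambda^{*2}+\lambda^2\tau_\lambda^{*3}.$$

Theorem 2 gives $\|\Theta\|\le C$. By reversibility $\|p_k(Y_0,\cdot)\|_2\le C\sigma^k$, so $\mathbb E\,\Theta(Y_{-k},Y_k)\le C\sigma^{2k}$. Applying Jensen's inequality to the first term, we get $\mathbb EU\ge(c-C\sigma^{2k})\chi^2$. Fix $k$ so large that $\mathbb EU\ge c\chi^2$.

Next we claim that $\mathbb E[U\eta(\mathbb B)]\le C\chi^2$. The Mecke formula replaces $\eta(\mathbb B)$ by a third added point, integrated over $\mathbb B$. Each pair of vertices counted by $U$ is then joined by disjoint paths with Poisson interiors to two different added points. By Lemma 9 the expected number of such pairs is at most $6(\chi^*)^2$, which proves the claim.

It follows that $\mathbb E[U;\eta(\mathbb B)\le\ell]\ge c\chi^2$ for a large fixed $\ell$. Lemma 13 now gives
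$$\int\mathbb E\,\Sigma((o,a))\,\mathcal P(da)\ge c\chi^2 .$$

Consider the nondecreasing function
$$I(\lambda)=\frac{\chi-1}{\lambda}=\iint\tau_\lambda((o,a),\mathbf y)\,\nu(d\mathbf y)\,\mathcal P(da).$$
Increase the intensity inside a bounded window, keep only the event that exactly one point is added, and then let the window grow. This bounds the lower right derivative of $I$ from below by the integrated probability that one added point creates the connection. By unimodularity and the Mecke formula, that quantity equals $\lambda^{-2}\,\mathbb E^o\sum\#K\,\#K'$, summed over ordered pairs of distinct clusters of $\xi$ adjacent to the root.

Hence $I'\ge cI^2$ almost everywhere near $\lambda_T$. Integrating the monotone function $-1/I$ gives $\chi(\lambda)\le C/(\lambda_T-\lambda)$.

**Step 3: the cluster tail, and the upper bound on the percolation probability.** Put $M(\lambda,h)=1-\mathbb E^o_\lambda e^{-h\#K_o}$ and $\theta(\lambda)=\mathbb P^o_\lambda(\#K_o=\infty)$. For $\lambda_T/2\le\lambda<\lambda_T$ and $\lambda'>\lambda$, (14) gives
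$$1-M(\lambda',h)=\mathbb E^o_\lambda\Big[e^{-h\#K_o}(\lambda'/\lambda)^{\#K_o-1}e^{-(\lambda'-\lambda)\int c_{K_o}d\nu}\Big].$$
By the Mecke formula, $\lambda\,\mathbb E^o_\lambda\int c_{K_o}d\nu=\chi-1$. Jensen's inequality then yields
$$M(\lambda',h)\le\big(h+C(\lambda'-\lambda)^2\big)\chi(\lambda).$$
Taking $\lambda=\lambda_T-\varepsilon$, $\lambda'=\lambda_T+\varepsilon$ and $h\downarrow0$ gives $\theta(\lambda_T+\varepsilon)\le C\varepsilon$. Taking $\lambda=\lambda_T-n^{-1/2}$, $\lambda'=\lambda_T$ and $h=1/n$ gives $\mathbb P^o_{\lambda_T}(\#K_o\ge n)\le Cn^{-1/2}$.

For the matching lower bound, Lemma 9 gives the tree-graph inequality $\mathbb E^o(\#K_o)^2\le(\chi^*)^3$. Combine it with the upper tail bound just proved. For a large constant $L$ and $\lambda$ just below $\lambda_T$, cluster sizes outside $[\chi^2/L,L\chi^2]$ contribute at most $\chi/2$ to $\chi$. Hence
$$\mathbb P^o_{\lambda}(\#K_o\ge\chi^2/L)\ge\frac1{2L\chi}.$$
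Take $\lambda=\lambda_T-c_1n^{-1/2}$ with $c_1$ small. Steps 1 and 2 and monotonicity give $\mathbb P^o_{\lambda_T}(\#K_o\ge n)\ge cn^{-1/2}$.

**Step 4: the lower bound on the percolation probability.** Let $M^*(\lambda,h)$ be the essential supremum, over the mark of the root, of $1-\mathbb E_\lambda e^{-h\#K_o}$. We claim that if $h>0$ and $M^*(\lambda,h)\le t<1$, then $\chi((1-t)\lambda)<\infty$.

Explore $K_o$ breadth first. At each step, process one discovered vertex $\mathbf x$ by revealing its set $\zeta$ of undiscovered neighbours. If $S$ is the set already processed, then $\zeta$ is Poisson with finite intensity $\lambda\varphi(\mathbf x,\cdot)(1-c_S)\nu$. The points still undiscovered form a thinned connection model independent of $\zeta$.

Let $q_j$ be the conditional expectation of $e^{-h\#K_o}$, at intensity $\lambda$, after $j$ steps. Given the past, write $q_{j+1}=q(\zeta)$. Adding a point $\mathbf y$ to $\zeta$ enlarges $K_o$ by at most the cluster of $\mathbf y$ in the thinned model. By Harris's inequality, $q>0$ and
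$$(1-t)\,q(\zeta)\le q(\zeta\cup\{\mathbf y\})\le q(\zeta).$$
So $q$ and $(1-t)^{\#\zeta}/q$ are both decreasing in $\zeta$. A second application of Harris's inequality gives
$$\frac{\mathbb E[(1-t)^{\#\zeta}/q(\zeta)]}{\mathbb E[(1-t)^{\#\zeta}]}\le\frac1{\mathbb E\,q(\zeta)}=\frac1{q_j}.$$
Weighting the law of $\zeta$ by $(1-t)^{\#\zeta}$ changes $\lambda$ into $(1-t)\lambda$. Thus $1/q_j$ is a supermartingale for the exploration at intensity $(1-t)\lambda$. If $s$ vertices have been discovered, then $1/q_j\ge e^{hs}$. Hence $\mathbb E^o_{(1-t)\lambda}e^{h\#K_o}\le1/(1-t)$, which proves the claim.

For $\lambda>\lambda_T$, the claim forces $M^*(\lambda,h)\ge1-\lambda_T/\lambda$. Since $s\mapsto1-e^{-hs}$ is subadditive, the argument for (13) gives $M^*\le h+\lambda\Delta M$. Letting $h\downarrow0$,
$$\theta(\lambda)\ge\frac{\lambda-\lambda_T}{\lambda^2\Delta}.$$
So $\lambda_c=\lambda_T$, and the proof is complete. ∎
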